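\documentclass[12pt,final]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,hyperref}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\dtv}{d_{\textsc{tv}}}
\newcommand{\tmix}{t_{\textsc{mix}}}
\newcommand{\trel}{t_{\textsc{rel}}}
\newcommand{\RW}{{\textsc{rw}}}
\newcommand{\eps}{\varepsilon}

\title{The exclusion process at all densities:\\ when is cutoff universal?}
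\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine the numbers of particles for which cutoff is universal in the symmetric exclusion process. With $k\to\infty$ particles on $n\ge 2k$ sites, Peres' product condition implies cutoff for every choice of rates in exactly two regimes: when $k$ is of order $n$, and when $k=n^{1/2+o(1)}$. In particular, $n^{1/2+o(1)}$ particles exhibit cutoff on every sequence of connected bounded-degree graphs. The positive results follow from an estimate valid for all graphs and all $k$: a few relaxation times after the process has started to mix, its distance to equilibrium is governed by an explicit one-particle quantity. We also deduce that the mixing window never exceeds the mixing time of a single particle by more than a constant factor.
\end{abstract}

\tableofcontents

\newpage
\section{Introduction}
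\subsection{Exclusion process}
Let $G$ be a connected weighted graph, given by a set $V$ of $n$ vertices and symmetric rates $w(x,y)\ge0$. Put a card on each vertex, and swap the cards at $x$ and $y$ at rate $w(x,y)$. We write $\xi_t(x)$ for the position at time $t$ of the card that started at $x$. The random permutation $\xi_t$ is the \emph{interchange process}. Given a set $A$ of $k$ vertices, the random set $\zeta_t:=\xi_t(A)$ is the \emph{$k$-particle exclusion process} started from $A$. It is the Markov chain on $\binom Vk$ with generator
\begin{equation}
\cL F(\zeta)\ :=\ \sum_{x\in\zeta}\sum_{y\notin\zeta}w(x,y)\big(F(\zeta\cup\{y\}\setminus\{x\})-F(\zeta)\big).
\end{equation}
Particles and holes play symmetric roles, so we always assume that $1\le k\le n/2$. The \emph{density} is $\rho:=k/n$. The law of $\zeta_t$ converges to the uniform law $\pi$ on $\binom Vk$, and we set
\begin{equation}
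d(t):=\max_{|A|=k}\dtv\big(\mathrm{Law}(\xi_t(A)),\pi\big),\qquad
\tmix(\eps):=\min\{t\ge0\colon d(t)\le\eps\},
\end{equation}
with $\tmix:=\tmix(1/e)$. Along a sequence of instances $(G,k)$, whose index will be kept implicit, there is \emph{cutoff} if $\tmix(\eps)/\tmix(1-\eps)\to1$ for every $\eps\in(0,1/2)$.

For a long time, cutoff was known only in a few geometries. Lacoin and Leblond \cite{LL} proved it on the complete graph. Lacoin proved it on the path \cite{LacoinPath}, confirming a prediction of Wilson \cite{Wilson}, and on the cycle \cite{LacoinCycle}. Tori of higher dimension were treated very recently by Chen \cite{Chen} and by Hermon, Kozma and Salez \cite{HKS}. In other geometries, most work has concerned the order of magnitude of $\tmix$, see \cite{Morris,Oliveira,HP,AK,Alon}. For the hypercube and other high-dimensional products, this order was found by Hermon and Salez \cite{HS} for the whole interchange process, and they asked whether it could be refined to a cutoff.

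Throughout, $\lesssim$ and $\asymp$ hide universal positive constants, unless a subscript indicates a dependence. The letter $C_\eps$ denotes a constant that depends only on $\eps$ and may change from line to line.

\subsection{The big picture}
Each card performs the random walk with semigroup $P_t=e^{-tL}$, where
\begin{equation}
Lf(x)\ :=\ \sum_{y\in V}w(x,y)\big(f(x)-f(y)\big).
\end{equation}
Let $\tmix^\RW$ be the mixing time of this walk and $\trel$ its inverse spectral gap. By the theorem of Caputo, Liggett and Richthammer \cite{CLR}, $\trel$ is also the relaxation time of the exclusion process, for every $k$. For any reversible chain, cutoff requires Peres' \emph{product condition}
\begin{equation}\label{product}
\tmix/\trel\ \longrightarrow\ \infty.
\end{equation}
This condition is not sufficient in general, as was shown by Aldous and by Pak (see \cite[Chapter 18]{LP}). We say that cutoff is \emph{universal} in a class of chains if (\ref{product}) is sufficient within that class.

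There are good reasons to expect universality for the exclusion process. Salez \cite{Salez} proved it in the presence of reservoirs, which destroy the conservation of particles. In the conservative setting, the closest result is the following.

\begin{theorem}[Hermon, Kozma and Salez \cite{HKS}]\label{th:HKS}
Suppose that $n\to\infty$, that $k=n^{1-o(1)}$, and that $n\max_xP_{u\trel}(x,x)$ stays bounded for each fixed $u>0$. Then there is cutoff at time $\frac12\trel\log n$.
\end{theorem}

The assumption on return probabilities covers graphs of moderate growth, but neither expanders nor the hypercube. The assumption on $k$ excludes all polynomially small densities. At the other extreme, a single particle is just a random walk, for which universality fails. One would thus like to know how many particles are needed for cutoff to become universal. As Table \ref{table} shows, the answer is not monotone in $k$.

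\begin{table}[h]
\begin{center}
\begin{tabular}{|c|c|}
\hline
Number of particles & Does (\ref{product}) imply cutoff on all graphs?\\
\hline
$1\ll k\le n^{1/2-\eta}$ & no\\
\hline
$k=n^{1/2+o(1)}$ & yes\\
\hline
$n^{1/2+\eta}\le k\ll n$ & no\\
\hline
$k\asymp n$ & yes\\
\hline
\end{tabular}
\caption{\label{table}The four regimes. Here $\eta>0$ is fixed and arbitrary.}
\end{center}
\end{table}

\section{Results}
\subsection{Universality of cutoff}
Our main result is the following dichotomy. It is exhaustive, in the sense that any sequence $(n,k)$ with $k\to\infty$ has a subsequence to which one of the two cases applies.

\begin{theorem}[Universality]\label{th:main}
Let $k\to\infty$ and $n\ge2k$.
\begin{enumerate}[(i)]
\item Suppose that $k=n^{1/2+o(1)}$, or that $k/n$ stays bounded away from $0$. Then, for any choice of weighted graphs, cutoff is equivalent to the product condition.
\item Suppose that $k=o(n)$ and that $\log k/\log n$ stays bounded away from $1/2$. Then there are weighted graphs on which the product condition holds but cutoff does not.
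\end{enumerate}
\end{theorem}

On graphs of bounded degree, the product condition turns out to be automatic, so no hypothesis remains at all.

\begin{corollary}[Bounded degrees]\label{co:bounded}
On every sequence of connected graphs with unit rates, bounded degrees and $n\to\infty$, the exclusion process with $k=n^{1/2+o(1)}$ particles exhibits cutoff. The same holds if $k/n$ stays bounded away from $0$.
\end{corollary}

\begin{remark}[Why the square root?]
We will see that cutoff can fail in only one way: some particle, starting from the set $A$ of size $k$, is found in a set of size at most $n/k$, which at equilibrium has a good chance of being empty. The expected number of such particles is a value $\langle\one_A,P_t\one_Y\rangle$ of a positive semi-definite form. When $k=\sqrt n$, the sets $A$ and $Y$ range over the same family. The maximum is then attained on the diagonal, where the spectral gap forces it to relax quickly. For other values of $k$, the maximum can sit far from the diagonal and remain almost constant for a long time.
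\end{remark}

\subsection{Width of the window}
The first half of Theorem \ref{th:main} comes from non-asymptotic bounds on the \emph{window}
\begin{equation}
\mathrm{w}(\eps)\ :=\ \tmix(\eps)-\tmix(1-\eps).
\end{equation}
They involve the two parameters
\begin{equation}
N:=\min\left(k,\frac nk\right),\qquad \Lambda:=\left|\log\frac{k^2}{n}\right|=\log\frac{n}{N^2}.
\end{equation}

\begin{theorem}[Window]\label{th:window}
For every connected weighted graph, every $k\le n/2$ and every $\eps\in(0,1/2)$,
\begin{align}
\mathrm{w}(\eps)&\le C_\eps\,\tmix^\RW,\label{w1}\\
\mathrm{w}(\eps)&\le C_\eps\,\trel+\frac12\,\trel\log\frac nk.\label{w2}
\end{align}
If moreover $k\ge n^{15/32}$, then
\begin{equation}\label{w3}
\mathrm{w}(\eps)\ \le\ C_\eps\,\trel+\frac{16\Lambda}{\log n}\,\tmix(1-\eps).
\end{equation}
\end{theorem}

By (\ref{w1}), there is cutoff at any density as soon as the $k$ particles mix much more slowly than a single one. The theorem also applies to the two geometries left open in \cite{HKS}.

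\begin{corollary}[High-dimensional graphs]\label{co:high}
With unit rates, cutoff occurs
\begin{enumerate}[(i)]
\item on cartesian products of $D\to\infty$ connected graphs of a fixed size $\ell\ge2$, such as the hypercube, whenever $\log k/\log D\to\infty$;
\item on bounded-degree expanders, whenever $k=n^{1-o(1)}$.
\end{enumerate}
\end{corollary}

The second half of Theorem \ref{th:main} is contained in the next result. It also shows that neither the factor $\log(n/k)$ in (\ref{w2}) nor the linear dependence on $\Lambda/\log n$ in (\ref{w3}) can be improved.

\begin{theorem}[Sharpness]\label{th:sharp}
Fix $\eta\in(0,1]$. Suppose that $N\to\infty$ and $\Lambda\ge\eta\log n$. Then there are $\eps\in(0,1/2)$, depending only on $\eta$, and weighted graphs such that, eventually,
\begin{equation}
\tmix\ \asymp_\eta\ \mathrm{w}(\eps)\ \asymp_\eta\ \trel\log N,\qquad
\mathrm{w}(\eps)\ \ge\ \frac{\eta}{14000}\,\tmix(1-\eps).
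\end{equation}
\end{theorem}

\subsection{A one-particle obstruction}
Starting from $A$, the site $y$ is occupied at time $t$ with probability $P_t\one_A(y)$. Define the \emph{overload} as the expected number of particles on the sites where this probability is more than three times its equilibrium value:
\begin{equation}
\fm(t)\ :=\ \max_{|A|=k}\ \sum_{y\colon P_t\one_A(y)>3\rho}P_t\one_A(y).
\end{equation}
It depends only on the motion of one particle. The following estimate, which underlies all our positive results, says that it is the only thing that can delay mixing once mixing has begun.

\begin{theorem}[Overload]\label{th:overload}
For every connected weighted graph, every $k\le n/2$ and every $t\ge0$,
\begin{equation}\label{overload:lower}
d(t)\ \ge\ \frac1{11}\min\big(\fm(t),1\big).
\end{equation}
Conversely, if $\eps\in(0,1/2)$ and $d(t)\le1-\eps$, then for all $s\ge0$,
\begin{equation}\label{overload:upper}
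d(t+s)\ \le\ \frac2\eps\,\fm(t)+C_\eps\exp\left(-\frac{s}{9\trel}\right).
\end{equation}
\end{theorem}

This immediately gives a necessary and sufficient condition for cutoff, valid for all $k$.

\begin{corollary}[Criterion]
Cutoff occurs if and only if the product condition holds and $\fm\big((1+\delta)\tmix(1-\eps)\big)\to0$ for all $\delta>0$ and $\eps\in(0,1/2)$.
\end{corollary}

\begin{remark}[What is not proved]
Unlike Theorem \ref{th:HKS}, our results do not locate the cutoff. We do not know whether, to first order, $\tmix$ always agrees with the mixing time of $k$ independent walkers. The graphs in Theorem \ref{th:sharp} have rates of very different sizes, and we make no claim about bounded-degree counterexamples. Finally, our upper bounds rely on negative dependence, and do not extend to labelled particles.
\end{remark}

\section{Proof of the main results}
\subsection{Proof outline}
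The proof has five steps.
\begin{enumerate}
\item The law of $\zeta_t$ is strongly Rayleigh, so linear and quadratic statistics concentrate under it. If it is not almost singular with respect to $\pi$, its means and covariances must therefore be close to those of $\pi$. This is done in Section \ref{sec:SR}.
\item In Section \ref{sec:per}, we bound every centered moment of a strongly Rayleigh measure by a permanent of covariances. The control of the first two moments thus extends to all orders, at an exponential cost.
\item This cost is absorbed in $O(\trel)$ units of time, because correlations of order $j$ decay at a rate proportional to $j/\trel$. Theorem \ref{th:overload} follows, see Section \ref{sec:harmonic}.
\item What remains is a question about the one-particle semigroup: how fast does the overload vanish? We answer it in Section \ref{sec:root}, where the square root appears.
\item Finally, in Section \ref{sec:example}, we build graphs on which the overload persists.
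\end{enumerate}
Norms and inner products on $\R^V$ refer to the counting measure. We identify a set $\zeta$ with its indicator vector $(\zeta_x)_{x\in V}$.

\subsection{Strongly Rayleigh measures}\label{sec:SR}
A probability measure $\mu$ on subsets of $V$ is \emph{strongly Rayleigh} if the polynomial $\EE_\mu\left[\prod_{x\in\zeta}u_x\right]$ does not vanish when all the $u_x$ have positive imaginary part. We use the following known facts.

\begin{theorem}[Borcea, Br\"and\'en and Liggett \cite{BBL}]\label{th:BBL}
The law of the exclusion process started from a fixed set is strongly Rayleigh at all times, and so is $\pi$. The strong Rayleigh property is preserved under taking marginals and under conditioning on the values of some coordinates. It implies negative association.
\end{theorem}

\begin{theorem}[Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV}]\label{th:ALOV}
Let $\mu$ be a strongly Rayleigh measure on $\binom Vk$. The Markov chain that removes a uniformly chosen element and then resamples from $\mu$ conditionally on containing the $k-1$ others has spectral gap at least $1/k$.
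\end{theorem}

The Dirichlet form of this chain is an expected conditional variance, and a variance is at most the mean squared distance to any constant. Hence, for any function $F$ on subsets of $V$,
\begin{equation}\label{poincare}
\Var_\mu(F)\ \le\ \sum_{x\in V}\EE_\mu\left[\zeta_x\big(F(\zeta)-F(\zeta\setminus\{x\})\big)^2\right].
\end{equation}

Given a strongly Rayleigh measure $\mu$ on $\binom Vk$, we write
\begin{equation}
p_x:=\EE_\mu[\zeta_x],\qquad \kappa_{xy}:=-\Cov_\mu(\zeta_x,\zeta_y)\one_{(x\ne y)},\qquad S:=\Big(\sum_{x,y}\kappa_{xy}^2\Big)^{1/2}.
\end{equation}
Negative association and the conservation of $\sum_y\zeta_y$ give
\begin{equation}\label{kappa}
0\le\kappa_{xy}\le p_xp_y,\qquad \sum_y\kappa_{xy}=p_x(1-p_x)\le p_x.
\end{equation}
Consequently, for every $b\in\R^V$,
\begin{equation}\label{linear}
\Var_\mu\Big(\sum_xb_x\zeta_x\Big)\ \le\ \sum_xb_x^2p_x+\sum_{x,y}\kappa_{xy}|b_xb_y|\ \le\ 2\sum_xb_x^2p_x.
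\end{equation}
We also recall the principle of distinguishing statistics: if $\dtv(\mu,\pi)\le1-\eps$, then
\begin{equation}\label{distinguish}
\big|\EE_\mu[F]-\EE_\pi[F]\big|\ \le\ \frac{\sqrt{\Var_\mu(F)}+\sqrt{\Var_\pi(F)}}{\sqrt\eps}.
\end{equation}
Indeed, the normalized common part of $\mu$ and $\pi$ has density at most $1/\eps$ with respect to each of them, and one compares both means to the mean under this common part.

\begin{lemma}[Means]\label{lm:means}
If $\mu$ is strongly Rayleigh on $\binom Vk$ and $\dtv(\mu,\pi)\le1-\eps$, then
\begin{equation}\label{means}
\sum_{x\in V}\frac{(p_x-\rho)^2}{p_x+\rho}\ \le\ \frac4\eps.
\end{equation}
\end{lemma}
\begin{proof}
Call $T$ the left-hand side, and take $F=\sum_xb_x\zeta_x$ with $b_x=(p_x-\rho)/(p_x+\rho)$. Then $\EE_\mu[F]-\EE_\pi[F]=T$, while $\Var_\mu(F)+\Var_\pi(F)\le2T$ by (\ref{linear}). So (\ref{distinguish}) gives $T\le2\sqrt{T/\eps}$.
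\end{proof}

\begin{lemma}[Covariances]\label{lm:cov}
If in addition $\max_xp_x\le6\rho$, then
\begin{equation}
\|p-\rho\|_2^2\le C_\eps\,\rho\qquad\text{and}\qquad S\le C_\eps\,\rho.
\end{equation}
\end{lemma}
\begin{proof}
The first bound follows from (\ref{means}). For the second, write $\delta:=\rho-p$ and $S_x^2:=\sum_y\kappa_{xy}^2$. By (\ref{kappa}), the symmetric matrix $\kappa$ has operator norm at most $6\rho$, and $S_x^2\le6\rho p_x^2$. Consider the statistic
\begin{equation*}
F(\zeta):=\frac12\sum_{x,y}\kappa_{xy}(\zeta_x-p_x)(\zeta_y-p_y).
\end{equation*}
For $x\in\zeta$, we have $F(\zeta)-F(\zeta\setminus\{x\})=F_x(\zeta)$, where $F_x(\zeta):=\sum_y\kappa_{xy}(\zeta_y-p_y)$.

Under $\mu$, the mean of $F$ is $-S^2/2$. If $p_x>0$, the law $\mu(\cdot\,|\,\zeta_x=1)$ is strongly Rayleigh, with marginals $p_y-\kappa_{xy}/p_x\le6\rho$ at the sites $y\neq x$. Under it, $F_x$ has mean $-S_x^2/p_x$, and variance at most $12\rho S_x^2$ by (\ref{linear}). Thus (\ref{poincare}) gives
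\begin{equation*}
\Var_\mu(F)\ \le\ \sum_{x\colon p_x>0}\left(12\rho p_xS_x^2+\frac{S_x^4}{p_x}\right)\ \le\ 108\,\rho^2S^2.
\end{equation*}

Under $\pi$, two distinct coordinates have covariance $-\rho(1-\rho)/(n-1)$, so that
\begin{equation*}
\big|\EE_\pi[F]\big|\ \le\ \frac12\big|\langle\delta,\kappa\delta\rangle\big|+\frac{k\rho}{2(n-1)}\ \le\ C_\eps\,\rho^2.
\end{equation*}
Conditionally on $\zeta_x=1$, the other marginals lie in $[\rho-1/n,\rho]$. Hence $F_x$ has conditional mean at most $|(\kappa\delta)_x|+6\rho/n$ in absolute value, and conditional variance at most $2\rho S_x^2$. Using (\ref{poincare}) again, together with $1/n\le\rho$, we find
\begin{equation*}
\Var_\pi(F)\ \le\ 2\rho^2S^2+2\rho\|\kappa\delta\|_2^2+\frac{72\rho^3}{n}\ \le\ 2\rho^2S^2+C_\eps\,\rho^4.
\end{equation*}
Inserting these estimates into (\ref{distinguish}) yields $S^2\le C_\eps(\rho S+\rho^2)$, and the claim follows.
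\end{proof}

\subsection{Permanents}\label{sec:per}
We now pass from two-point correlations to all correlations. For $B\subseteq V$, set
\begin{equation}
g_B\ :=\ \EE_\mu\Big[\prod_{x\in B}(\zeta_x-p_x)\Big],
\end{equation}
and let $\kappa_B$ be the restriction of $\kappa$ to $B\times B$. The proof of the next lemma combines two classical ideas. The coefficients of a stable polynomial are controlled by those of degree at most two, as in Sz\'asz's inequality (see \cite{BB}). Optimizing over a rescaling of the variables then produces a permanent, as in the work of Gurvits \cite{Gurvits}.

\begin{lemma}[Permanental bound]\label{lm:per}
If $\mu$ is strongly Rayleigh, then $g_B^2\le e^{|B|}\,\per(\kappa_B)$ for all $B\subseteq V$.
\end{lemma}
\begin{proof}
We may assume that $j:=|B|\ge2$. Fix $r\in(0,\infty)^B$ and consider the real polynomial
\begin{equation*}
q(z):=\EE_\mu\Big[\prod_{x\in B}\big(1+zr_x(\zeta_x-p_x)\big)\Big].
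\end{equation*}
If $\mathrm{Im}\,z>0$, then
\begin{equation*}
1+zr_x(\zeta_x-p_x)=(1-zr_xp_x)\,u_x^{\zeta_x},\qquad\text{where }u_x:=1+\frac{zr_x}{1-zr_xp_x}
\end{equation*}
has positive imaginary part. As the marginal of $\mu$ on $B$ is strongly Rayleigh, $q(z)\neq0$. Hence all roots of $q$ are real, and $q(z)=\prod_{i=1}^j(1+\alpha_iz)$ with $\alpha_i\in\R$. Reading off the coefficients of $z$, $z^2$ and $z^j$, we obtain
\begin{equation*}
\sum_i\alpha_i=0,\qquad\sum_i\alpha_i^2=\langle r,\kappa_Br\rangle,\qquad\prod_i\alpha_i=g_B\prod_{x\in B}r_x.
\end{equation*}
By the inequality of arithmetic and geometric means,
\begin{equation}\label{amgm}
g_B^2\prod_{x\in B}r_x^2\ \le\ \left(\frac{\langle r,\kappa_Br\rangle}{j}\right)^j.
\end{equation}
Now add $\theta>0$ to every entry of $\kappa_B$, and call the result $\kappa'$. This matrix is symmetric with positive entries, so by Sinkhorn's theorem \cite{Sinkhorn} we can choose $r$ such that $(r_x\kappa'_{xy}r_y)_{x,y\in B}$ is doubly stochastic. For this choice, the right-hand side of (\ref{amgm}) is at most $1$. On the other hand, a doubly stochastic $j\times j$ matrix has permanent at least $j!/j^j\ge e^{-j}$, by the theorem of Egorychev and Falikman (see \cite{Gurvits}). Therefore
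\begin{equation*}
g_B^2\ \le\ \prod_{x\in B}r_x^{-2}\ \le\ e^j\,\per(\kappa'),
\end{equation*}
and it remains to let $\theta\to0$.
\end{proof}

\begin{lemma}[Higher moments]\label{lm:moments}
Under the assumptions of Lemma \ref{lm:cov}, for all $j\ge1$,
\begin{equation}
\sum_{|B|=j}\Big(\EE_\mu\Big[\prod_{x\in B}(\zeta_x-\rho)\Big]\Big)^2\ \le\ (C_\eps\,\rho)^j.
\end{equation}
\end{lemma}
\begin{proof}
A permutation of a subset of $V$ is a collection of disjoint cycles. The entries of $\kappa$ are non-negative and its diagonal is zero. Dropping the disjointness constraint, we get for $z\ge0$
\begin{equation*}
\sum_{B\subseteq V}z^{|B|}\per(\kappa_B)\ \le\ \exp\Big(\sum_{l\ge2}\frac{z^l\,\tr(\kappa^l)}{l}\Big)\ \le\ \exp\Big(\sum_{l\ge2}\frac{(zS)^l}{l}\Big).
\end{equation*}
The right-hand side is at most $e$ when $zS\le1/2$. By Lemma \ref{lm:per}, it follows that
\begin{equation*}
\sum_{|B|=i}g_B^2\ \le\ e\,(2eS)^i\qquad\text{for all }i\ge0.
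\end{equation*}
Next, we expand
\begin{equation*}
\EE_\mu\Big[\prod_{x\in B}(\zeta_x-\rho)\Big]=\sum_{B'\subseteq B}g_{B'}\prod_{x\in B\setminus B'}(p_x-\rho).
\end{equation*}
By the Cauchy--Schwarz inequality, the sum in the statement is thus at most
\begin{equation*}
2^j\sum_{i=0}^je\,(2eS)^i\,\|p-\rho\|_2^{2(j-i)},
\end{equation*}
and Lemma \ref{lm:cov} concludes the proof.
\end{proof}

\subsection{Harmonic analysis}\label{sec:harmonic}
We recall the classical decomposition of functions on a slice, see e.g.\ \cite{FM}. A family of real numbers $a=(a_B)_{|B|=j}$ is \emph{harmonic} if $\sum_{x\notin B'}a_{B'\cup\{x\}}=0$ whenever $|B'|=j-1$. Equivalently, the polynomial
\begin{equation}
F_a(\zeta)\ :=\ \sum_{|B|=j}a_B\prod_{x\in B}\zeta_x
\end{equation}
is unchanged when the same constant is added to all variables. These polynomials form a space $\cH_j$, and $L^2(\pi)$ is the orthogonal sum of $\cH_0,\ldots,\cH_k$. Each $\cH_j$ is an irreducible representation of the symmetric group, and in particular is invariant under $\cL$. Moreover, with $(k)_j$ denoting the falling factorial,
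\begin{equation}\label{norm}
\EE_\pi\left[F_a^2\right]\ =\ \frac{(k)_j\,(n-k)_j}{(n)_{2j}}\,\|a\|_2^2\ \ge\ \left(\frac{\rho}{2e^2}\right)^j\|a\|_2^2.
\end{equation}
(By Schur's lemma, it is enough to check the equality on a product of $j$ differences $\zeta_x-\zeta_y$ over disjoint pairs. The inequality uses $(m)_j\ge(m/e)^j$ and $k\le n/2$.)

The next lemma is due to Alon \cite{Alon}, who proves it for more general representations. It rests on a consequence of the octopus inequality of \cite{CLR}, developed in \cite{AK,HS} and put in the following form in \cite[Proposition 3]{HKS}: for every $s\ge0$, the Dirichlet form of the exclusion process with rates $P_s(x,y)$ is at most $s$ times that with rates $w(x,y)$. We include the short deduction to fix the constant. From now on, we write
\begin{equation}
Q_t:=P_t-\frac1n\one\one^{\top},\qquad\text{so that}\qquad\|Q_t\|_{2\to2}=e^{-t/\trel}.
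\end{equation}

\begin{lemma}[Decay of correlations]\label{lm:gap}
For $1\le j\le k$, the eigenvalues of $-\cL$ on $\cH_j$ are at least $j/(9\trel)$.
\end{lemma}
\begin{proof}
The map $a\mapsto F_a$ commutes with permutations of $V$. So it suffices to bound from below the Dirichlet form of the $j$-particle process at a harmonic $a$. Take $s:=\trel\log8$, so that $\|Q_s\|_{2\to2}=1/8$. For $|B'|=j-1$, let $v_{B'}(x):=a_{B'\cup\{x\}}\one_{(x\notin B')}$. These vectors have sum zero, and their squared norms add up to $j\|a\|_2^2$. With rates $P_s$, the Dirichlet form is
\begin{align*}
\cE(a)&=\sum_{|B|=j}a_B^2\big(j-\langle\one_B,P_s\one_B\rangle\big)-\sum_{|B'|=j-1}\ \sum_{x\ne y}P_s(x,y)v_{B'}(x)v_{B'}(y)\\
&\ge\left(j-\frac{j^2}{n}-\frac j8\right)\|a\|_2^2-\sum_{|B'|=j-1}\langle v_{B'},Q_sv_{B'}\rangle\ \ge\ \frac j4\,\|a\|_2^2,
\end{align*}
because $j\le n/2$. The comparison recalled above and the bound $4\log8<9$ give the claim.
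\end{proof}

\begin{proposition}[Relaxation without overload]\label{pr:relax}
Let $\mu$ be a strongly Rayleigh measure on $\binom Vk$ whose marginals are at most $6\rho$, and suppose that $\dtv(\mu,\pi)\le1-\eps$. Then, for all $s\ge0$,
\begin{equation}
\dtv\big(\mu e^{s\cL},\pi\big)\ \le\ C_\eps\,e^{-s/(9\trel)}.
\end{equation}
\end{proposition}
\begin{proof}
Let $j\ge1$ and $F_a\in\cH_j$. We may replace each $\zeta_x$ by $\zeta_x-\rho$ in the definition of $F_a$. Lemma \ref{lm:moments} and (\ref{norm}) then give
\begin{equation*}
\big(\EE_\mu[F_a]\big)^2\ \le\ (C_\eps\,\rho)^j\|a\|_2^2\ \le\ (2e^2C_\eps)^j\,\EE_\pi[F_a^2].
\end{equation*}
In other words, the projection of the density $\mu/\pi$ onto $\cH_j$ has squared norm at most $C_\eps^j$, for a new constant $C_\eps$. By Lemma \ref{lm:gap},
\begin{equation*}
4\,\dtv^2\big(\mu e^{s\cL},\pi\big)\ \le\ \sum_{j\ge1}\left(C_\eps\,e^{-2s/(9\trel)}\right)^j.
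\end{equation*}
If the ratio of this series is at most $1/2$, we are done. Otherwise the claim is trivial, upon enlarging the constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:overload}]
Fix an initial set $A$. Let $\mu$ be the law of $\zeta_t$, so that $p=P_t\one_A$. Set $Y:=\{y\colon p_y>3\rho\}$ and $m:=\sum_{y\in Y}p_y$.

Since $p\le1$, there is $Y'\subseteq Y$ such that $m':=\sum_{y\in Y'}p_y$ lies in $[\min(m,1),2]$. The set $Y'$ contains a particle with probability at least $1-e^{-m'}$ under $\mu$, by negative association, and at most $\rho|Y'|\le m'/3$ under $\pi$. By concavity, $1-e^{-x}-x/3\ge x/11$ on $[0,2]$. This proves (\ref{overload:lower}).

For (\ref{overload:upper}), we may assume that $m\le\eps/2$. The measure $\mu':=\mu(\cdot\,|\,\zeta\cap Y=\emptyset)$ is strongly Rayleigh and satisfies $\dtv(\mu,\mu')\le m$. Its marginals are at most $3\rho/(1-m)\le6\rho$, and $\dtv(\mu',\pi)\le1-\eps/2$. Applying Proposition \ref{pr:relax} to $\mu'$, we get
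\begin{equation*}
\dtv(\mu e^{s\cL},\pi)\ \le\ m+C_\eps\,e^{-s/(9\trel)}.\qedhere
\end{equation*}
\end{proof}

\subsection{The square root}\label{sec:root}
Throughout this section, we fix $\eps\in(0,1/2)$ and set
\begin{equation}
t:=\tmix(1-\eps),\qquad M:=4/\eps,\qquad\cB_R:=\big\{f\colon V\to[0,1]\ \colon\ \|f\|_1\le R\big\}.
\end{equation}

\begin{lemma}[Bilinear estimate]\label{lm:bilinear}
For all $a\in\cB_k$ and $b\in\R^V$,
\begin{equation}\label{bilinear}
\big|\langle b,Q_ta\rangle\big|\ \le\ 4M\big(\|b\|_\infty+\sqrt\rho\,\|b\|_2\big).
\end{equation}
In particular, $\|Q_ta\|_2\le8M$ for all $a\in\cB_k$.
\end{lemma}
\begin{proof}
First let $a=\one_A$ with $|A|=k$, so that $Q_ta=p-\rho$, and (\ref{means}) applies. On the set $\{p>3\rho\}$, we have $p-\rho\le2(p-\rho)^2/(p+\rho)$, so $p-\rho$ has $\ell^1$ norm at most $2M$ there. On the complement, $p+\rho\le4\rho$, so $p-\rho$ has $\ell^2$ norm at most $2\sqrt{M\rho}$ there. This proves (\ref{bilinear}) with $2M$ in place of $4M$.

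By convexity, the same bound holds for all $a\in\cB_k$ with $\|a\|_1=k$. For a general $a\in\cB_k$, choose $\theta\in[0,1/2]$ such that $a':=(1-\theta)a+\theta\one$ has mass $k$, and use $Q_ta'=(1-\theta)Q_ta$. Finally, the choice $b=Q_ta$ gives $\|Q_ta\|_2^2\le4M(1+\|Q_ta\|_2)$, whence the last claim.
\end{proof}

The overload is controlled by the quantity
\begin{equation}
\Psi(u)\ :=\ \max\big\{\langle b,Q_ua\rangle\ \colon\ a\in\cB_k,\ b\in\cB_{n/k}\big\}.
\end{equation}
Indeed, let $u\ge t$, $|A|=k$, $p=P_u\one_A$ and $Y=\{p>3\rho\}$. Each $y\in Y$ contributes at least $\rho$ to the sum (\ref{means}), so $\one_Y/M\in\cB_{n/k}$. Since $p\le\frac32(p-\rho)$ on $Y$, we get $\fm(u)\le\frac32M\Psi(u)$. In view of Theorem \ref{th:overload}, we obtain the following implication, for any $u\ge t$:
\begin{equation}\label{strategy}
\Psi(u)\le\frac{\eps^2}{6M}\qquad\Longrightarrow\qquad\tmix(\eps)\le u+C_\eps\,\trel.
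\end{equation}
The heart of the matter is the next lemma. It says that when $k$ and $n/k$ are not too different, a short additional time suffices to treat both sides of the bilinear form alike.

\begin{lemma}[Balancing the two sides]\label{lm:balance}
Suppose that $\Lambda\le\frac1{16}\log n$, and set $\vartheta:=10\Lambda/\log n$. Then, for all $f\in\cB_{n/N}$,
\begin{equation}
\big\|Q_{(1+\vartheta)t/2}f\big\|_2\ \le\ C_\eps.
\end{equation}
\end{lemma}
\begin{proof}
Consider the semi-norm $\psi(f):=\|Q_{t/2}f\|_2=\langle f,Q_tf\rangle^{1/2}$. We first observe that, for $0<\theta\le R$,
\begin{equation}\label{diagonal}
0\le f\le\theta\quad\text{and}\quad\|f\|_1\le RN\qquad\Longrightarrow\qquad\psi(f)^2\le8M\,\theta^{1/2}R^{3/2}.
\end{equation}
To see this, apply (\ref{bilinear}) with $a=f/R$ and $b=f$. We have $a\in\cB_k$ because $N\le k$, and $\rho\|f\|_2^2\le\theta R$ because $\rho N\le1$.

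Now fix $f\in\cB_{n/N}$, and recall that $n/N=Ne^\Lambda$. By (\ref{diagonal}), $\psi(f)^2\le8Me^{2\Lambda}$. Let $g:=P_{\vartheta t/2}f$. Since $\vartheta\le1$ and $u\mapsto\|Q_uf\|_2^2$ is log-convex,
\begin{equation*}
\|g\|_2^2\ =\ \big\|Q_{\vartheta t/2}f\big\|_2^2+\frac{\|f\|_1^2}{n}\ \le\ \big(Ne^\Lambda\big)^{1-\vartheta}\big(8Me^{2\Lambda}\big)^{\vartheta}+e^\Lambda.
\end{equation*}
We have $N=\sqrt n\,e^{-\Lambda/2}$, so the assumption on $\Lambda$ implies $Ne^{-\Lambda}\ge n^{2/5}$ and $N\ge e^{4\Lambda}$. As $n^{2\vartheta/5}=e^{4\Lambda}$, we conclude that
\begin{equation*}
\|g\|_2^2\ \le\ 9MN\theta,\qquad\text{where }\theta:=e^{-3\Lambda}.
\end{equation*}
Split $g=g_1+g_2$, with $g_1:=g\one_{(g>\theta)}$. Then $0\le g_1\le1$ and $\|g_1\|_1\le\|g\|_2^2/\theta\le9MN$, while $0\le g_2\le\theta$ and $\|g_2\|_1\le Ne^\Lambda$. Two applications of (\ref{diagonal}) give
\begin{equation*}
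\psi(g_1)^2\le8M(9M)^{3/2},\qquad\psi(g_2)^2\le8M.
\end{equation*}
Thus $\psi(g)\le C_\eps$, which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:window}]
Fix $a\in\cB_k$, $b\in\cB_{n/k}$ and $s\ge0$. In each case, we bound $\Psi$ and then apply (\ref{strategy}).

Let $d^\RW(s)$ be the worst-case total-variation distance of one particle at time $s$. Then $\|Q_sb\|_\infty\le d^\RW(s)$ and $\|Q_sb\|_1\le2d^\RW(s)\,n/k$. Using $Q_sb$ as the test function in (\ref{bilinear}), we get
\begin{equation*}
\Psi(t+s)\ \le\ 10M\,d^\RW(s).
\end{equation*}
Since $d^\RW(j\tmix^\RW)\le(2/e)^j$ for all integers $j\ge1$ and $\trel\lesssim\tmix^\RW$, this proves (\ref{w1}).

Next, $\|Q_ta\|_2\le8M$ and $\|b\|_2^2\le n/k$, so that
\begin{equation*}
\Psi(t+s)\ \le\ 8M\sqrt{n/k}\ e^{-s/\trel}.
\end{equation*}
This proves (\ref{w2}).

We turn to (\ref{w3}). If $\Lambda\le\frac1{16}\log n$, then Lemma \ref{lm:balance} applies to both $a$ and $b$, and gives
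\begin{equation*}
\Psi\big((1+\vartheta)t+s\big)\ \le\ C_\eps\,e^{-s/\trel}.
\end{equation*}
If $\Lambda>\frac1{16}\log n$, the assumption $k\ge n^{15/32}$ forces $k\ge\sqrt n$. Then $b\in\cB_k$ too, and Lemma \ref{lm:bilinear} gives $\Psi(2t+s)\le64M^2e^{-s/\trel}$. In both cases, the time added to $t+s$ is at most $16\Lambda t/\log n$.
\end{proof}

Theorem \ref{th:main}(i) follows from (\ref{w3}) when $k=n^{1/2+o(1)}$, and from (\ref{w2}) when $k/n$ is bounded below. The two corollaries only require lower bounds on $t$, which Lemma \ref{lm:bilinear} provides.

\begin{proof}[Proof of Corollary \ref{co:bounded}]
We show that $t/\trel\to\infty$ whenever $k\to\infty$. Let $\Delta$ bound the degrees. Since $\|L\|_{2\to2}\le2\Delta$, we have $\|Q_t\one_A\|_2^2\ge e^{-4\Delta t}k/2$ for $|A|=k$. Hence, by Lemma \ref{lm:bilinear},
\begin{equation}\label{logk}
t\ \ge\ \frac{\log k-C_\eps}{4\Delta}.
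\end{equation}
Suppose that $t/\trel$ stays bounded along a subsequence. Then $\gamma:=1/\trel\to0$. Choose $\varphi$ with $L\varphi=\gamma\varphi$ and $\max\varphi=\|\varphi\|_\infty=1$, and let $T$ be the sum of the $k$ largest values of $|\varphi|$. We have $\|\varphi\|_2^2\le T+n(T/k)^2$. Apply (\ref{bilinear}) with $b=\varphi$, taking for $a$ the indicator of those among these $k$ sites where $\varphi$ has a given sign. This gives
\begin{equation*}
T\ \le\ 8Me^{\gamma t}\left(1+\sqrt T+\frac{T}{\sqrt k}\right),
\end{equation*}
so $T$ stays bounded.

On the other hand, if $\varphi(x)\ge1-u$, then $\sum_{y\sim x}(1-\varphi(y))\le\Delta u+\gamma$, so $\varphi(y)\ge1-\Delta u-\gamma$ at each neighbor $y$ of $x$. Thus $\varphi$ tends to $1$ uniformly on any ball of fixed radius around a maximizer. As the graphs are connected and $k\to\infty$, this forces $T\to\infty$, a contradiction. The product condition therefore holds, and Theorem \ref{th:main}(i) applies.
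\end{proof}

\begin{proof}[Proof of Corollary \ref{co:high}]
Part (ii) follows from (\ref{w2}) and (\ref{logk}). For (i), recall that $\tmix^\RW\lesssim_\ell\log D$. Let $\varphi$ be a non-constant eigenfunction of $L$ that depends only on the first coordinate, normalized by $\max\varphi=\|\varphi\|_\infty=1$. Its eigenvalue is at most $\ell$, and it equals $1$ on at least $n/\ell$ sites. Taking $a=\rho\varphi_+$ and $b=\varphi$ in (\ref{bilinear}) gives $e^{-\ell t}k/\ell\le8M\sqrt k$. Thus $t\gtrsim_\ell\log k$ eventually, and (\ref{w1}) concludes the proof.
\end{proof}

\subsection{Final construction}\label{sec:example}
It remains to prove Theorem \ref{th:sharp}. Graphs in which a walk drifts through layers of growing size are familiar from the counterexamples of Aldous and of Lubetzky and Sly \cite{LS}. Ours has two such lines, joined at their thin ends by a single edge. Each line alone is mixed by some time $t_1$. However, a particle that travels down one line, crosses the edge, and travels up the other can still be detected at a later time $t_2$. The crossing occurs with a probability bounded away from $0$ and $1$.

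\paragraph{The graph.}
All limits are taken as $N\to\infty$, with $\eta$ fixed. Set
\begin{equation}
c:=\frac{\eta}{20},\qquad a:=\frac{300}{c},\qquad t_1:=2a+86,\qquad t_2:=t_1+1.
\end{equation}
Our assumption on $\Lambda$ implies that $n\ge N^{2+40c}$. The vertices are partitioned into \emph{layers}. Saying that a layer $U$ \emph{leads} to a layer $U'$ at rate $r$ means that $w(x,y)=r/|U'|$ for all $(x,y)\in U\times U'$. A card then jumps from $U$ to $U'$ at rate $r$, and back at rate $r|U|/|U'|$. We use two building blocks.
\begin{itemize}
\item A \emph{ramp of duration $\alpha$} has layers indexed by $i=\nu,\ldots,J$, where
\begin{equation*}
J:=\left\lfloor\frac{c}{200}\log_2N\right\rfloor,\qquad\nu:=\lceil Je^{-\alpha}\rceil.
\end{equation*}
Layer $i$ has size $2^{i-\nu}$ and leads to the next one at rate $2i$. The backward rate from a layer $i>\nu$ is thus $i-1$. A ramp has at most $N^{c/200}$ vertices, and its first layer is a single vertex, called its \emph{foot}.
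\item The \emph{conveyor} has $h:=\lfloor c\log_2N\rfloor$ layers, of sizes $H,2H,\ldots,2^{h-1}H$, where $H:=\lceil N^{1+c}\rceil$. Each leads to the next one at rate $2v$, where $v:=h/60$. The backward rate inside the conveyor is thus $v$.
\end{itemize}
The \emph{first line} is a ramp of duration $a+40$. The \emph{second line} is a ramp of duration $a$ followed by the conveyor. The union $Z$ of the two lines satisfies $|Z|\le N^{1+3c}$, so that $|Z|^2=o(n)$. All other vertices form one more layer, the \emph{core}, to which the last layer of each line leads. Note that the backward rate from the conveyor to the second ramp is at most $1/N$.

Two vertices in the same layer are joined at rate $K$, where $K\ge n$ will be chosen very large. The motion of a card from layer to layer does not depend on $K$. Finally, the two feet are joined by an edge of rate $1$, the \emph{bridge}. The three lemmas below concern the graph \emph{without} its bridge.

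\begin{lemma}[Crossing times]\label{lm:cross}
Let $\tau$ be the exit time of a card from a ramp of duration $\alpha\in\{a,a+40\}$.
\begin{enumerate}[(i)]
\item The expected number of cards that stay in this ramp throughout $[0,2\alpha+6]$ is $o(1)$.
\item Starting from the foot, $\PP(\tau\le\alpha-3)\le0.1+o(1)$.
\item A card starting in the conveyor stays there throughout $[0,s]$ with probability at most $\exp\left(0.106\,h-0.088\,vs\right)$.
\item A card starting in the first layer of the conveyor avoids the core until time $54$ with probability $1-o(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X_s$ be the index of the layer occupied at time $s$, with $X_\tau=J+1$. For $\phi\in[1/2,1]$, the generator of $X$ maps the function $i\mapsto\phi^i$ to a function bounded above by $i\phi^{i-1}(1-\phi)(1-2\phi)$. Let $\phi(s)$ solve
\begin{equation*}
\phi'=(1-\phi)(1-2\phi),\qquad\phi(0)=1-e^{-\alpha}/10,
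\end{equation*}
and set $T:=\alpha+3$. Then $\phi(T-s)^{X_s}$ is a supermartingale up to time $\tau\wedge T$, so that
\begin{equation*}
\PP_i(\tau>T)\ \le\ \phi(0)^{-J}\phi(T)^i.
\end{equation*}
We have $\phi(0)^{-J}\le e^{\nu/9}$. The ratio $(2\phi-1)/(1-\phi)$ decays exactly like $e^{-s}$, so at time $T$ it is at most $10e^{-3}<1/2$. This means that $\phi(T)\le0.6$. By the symmetry of the killed semigroup, the expected number in (i) is
\begin{equation*}
\sum_x\PP_x(\tau>2T)\ =\ \sum_x\PP_x(\tau>T)^2\ \le\ e^{2\nu/9}\sum_{i\ge\nu}2^{i-\nu}(0.36)^i\ \le\ 4\,(0.45)^\nu,
\end{equation*}
which tends to $0$ because $\nu\to\infty$.

For (ii), the drift of $X$ at $i$ is at most $i+\nu$, so $e^{-s}(X_s+\nu)$ is a supermartingale up to time $\tau$. Hence $\PP_\nu(\tau\le\alpha-3)\le2\nu e^{\alpha-3}/J=2e^{-3}+o(1)$.

For (iii), let $X_s\in\{0,\ldots,h-1\}$ now be the index of the layer in the conveyor. The process $e^{0.088\,vs}(0.9)^{X_s}$, set to $0$ upon exit, is a supermartingale, and $(0.9)^{-h}\le e^{0.106\,h}$. Finally, (iv) is the law of large numbers for a biased walk of speed $v$, since $h/v=60$ and $h\to\infty$.
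\end{proof}

Call a card a \emph{survivor} if it avoids the core throughout $[0,t_1]$.

\begin{lemma}[Survivors]\label{lm:survivors}
With probability $1-o(1)$, the following hold at time $t_1$.
\begin{enumerate}[(i)]
\item There are at most $N^{c/4}$ survivors.
\item Every survivor starts and ends in the conveyor.
\item No other card both starts and ends in $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use first moments. The edges leaving a ramp have total rate at most $2JN^{c/200}$, so the expected number of cards that visit a ramp before time $t_1$ is $o(N^{c/4})$. Any other survivor stays in the conveyor throughout. Since $vt_1\ge10h/c$ and $c\le1/20$, Lemma \ref{lm:cross}(iii) bounds the expected number of those by $O(|Z|N^{-1.25})=o(1)$. This proves (i).

By time reversal, it is enough to prove (ii) for starting points. A survivor that starts in the first ramp stays there until time $t_1=2(a+40)+6$, which is ruled out by Lemma \ref{lm:cross}(i). The same lemma allows us to assume that all cards starting in the second ramp leave it before time $2a+6=t_1-80$. To survive, such a card must then either jump back from the conveyor to the ramp, which has probability at most $t_1/N$, or stay in the conveyor for $80$ units of time, which has probability at most $e^{-0.011\,h}=O(N^{-0.015\,c})$. A union bound over at most $N^{c/200}$ cards proves (ii).

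Finally, a card entering the core lands on a uniform vertex of it. As $P_s$ is doubly stochastic, the card lies in $Z$ at time $t_1$ with conditional probability at most $|Z|/(n-|Z|)$. Since $|Z|^2=o(n)$, this proves (iii).
\end{proof}

\begin{lemma}[Mixing without the bridge]\label{lm:nobridge}
If $K$ is large enough, then $d(t_1)=o(1)$.
\end{lemma}
\begin{proof}
Say that a random permutation is \emph{symmetric} if its law is invariant under left and right multiplication by permutations that preserve the layers. Such a law is determined by the law of the \emph{table} that counts, for each pair of layers $(U,U')$, the elements of $U$ sent to $U'$. The table is itself determined by its entries with $U,U'\subseteq Z$.

Choose $\delta>0$ so small that, with probability $1-o(1)$, no edge between distinct layers rings in $[0,\delta]\cup[t_1-\delta,t_1]$. Then choose $K$ so large that the edges inside the layers shuffle all of them in time $\delta$, up to a total-variation error $o(1)$. The law of $\xi_{t_1}$ is then within distance $o(1)$ of the symmetric law with the same table distribution.

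Suppose that the conclusions of Lemma \ref{lm:survivors} hold, and list the initial and final layers $(U_l,U_l')_{1\le l\le r}$ of the survivors. Thus $r\le N^{c/4}$, and all these layers have size at least $H$. Given this list, and for $0\le l\le r$, we construct a permutation $\sigma_l$ as follows. For $i=1,\ldots,l$, send a uniform unused element of $U_i$ to a uniform unused element of $U_i'$. Then complete the permutation with a uniform bijection. The permutation $\sigma_r$ is symmetric. With probability $1-O(|Z|^2/n)$, its completion sends no element of $Z$ into $Z$, and then it has the same table as $\xi_{t_1}$. Hence the laws of $\xi_{t_1}$ and $\sigma_r$ are at distance $o(1)$.

Since $\sigma_0$ is uniform, it remains to show that, for any list as above, any $|A|=k$ and any $l<r$,
\begin{equation}\label{planting}
\dtv\big(\mathrm{Law}(\sigma_l(A)),\mathrm{Law}(\sigma_{l+1}(A))\big)\ \le\ 4N^{-c/2}.
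\end{equation}
Condition on the first $l$ pairs. Under $\sigma_l$, the image $\zeta'$ of the rest of $A$ is a uniform subset of size $k'\in[k/2,k]$ of the $n'\ge n/2$ unused targets. The permutation $\sigma_{l+1}$ prescribes one more pair $(x,y)$, with $x$ and $y$ uniform in sets $X$ and $Y$ of size at least $H/2$.

If $x\notin A$, this conditions $\zeta'$ to avoid $y$, which changes its law by at most $k'/n'\le2/N$. If $x\in A$, this biases the law of $\zeta'$ by $|\zeta'\cap Y|$. The latter is a hypergeometric variable, whose variance is at most its mean, so the law changes by at most
\begin{equation*}
\frac12\sqrt{\frac{n'}{k'|Y|}}\ \le\ \sqrt{\frac{n}{kH}}.
\end{equation*}
When $N=n/k$, this is at most $N^{-c/2}$. When $N=k$, the event $\{x\in A\}$ itself has probability at most $2k/H\le2N^{-c}$. In both cases, (\ref{planting}) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sharp}]
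We now restore the bridge. With probability $e^{-t_1}$, it does not ring before time $t_1$. By Lemma \ref{lm:nobridge}, the law of $\zeta_{t_1}$ therefore dominates $e^{-t_1}$ times a probability measure within distance $o(1)$ of $\pi$, for every initial set. Consequently, for each fixed integer $j\ge1$,
\begin{equation}\label{upper}
d(jt_1)\ \le\ \left(1-e^{-t_1}\right)^j+o(1).
\end{equation}

On the other hand, with probability $e^{-t_2}$, the bridge rings exactly once in $[0,t_2]$ and does so at a time $s\in[a+36,a+37]$. Condition on this event and on $s$, and follow the card that crosses from the first foot to the second. Its past, read backwards, and its future are independent walks on the graph without the bridge. Their durations satisfy
\begin{equation*}
s\le(a+40)-3,\qquad t_2-s\le(a-3)+54.
\end{equation*}
By Lemma \ref{lm:cross}(ii) and (iv), with conditional probability at least $3/4$, this card starts in the first line and is in the second line at time $t_2$. Thus some card goes from the first line to the second with probability at least $\frac34e^{-t_2}$. By time reversal, the same holds with the two lines exchanged.

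If $N=k$, choose an initial set that contains the first line. Under $\pi$, the second line contains a particle with probability at most $k|Z|/n=o(1)$. If $N=n/k$, then $|Z|\le k$, and we choose an initial set that contains the second line. Under $\pi$, the first line contains a particle with probability at most $N^{c/200}/N=o(1)$. In both cases,
\begin{equation}\label{lower}
d(t_2)\ \ge\ \frac34e^{-t_2}-o(1).
\end{equation}
Set $\eps:=\frac12e^{-t_2}$. By (\ref{upper}) and (\ref{lower}), we eventually have
\begin{equation*}
\tmix(1-\eps)\le t_1\le\frac{14000}{\eta},\qquad t_1+1\le\tmix(\eps)\lesssim_\eta1.
\end{equation*}
In particular, $\mathrm{w}(\eps)\asymp_\eta1$ and $\mathrm{w}(\eps)\ge\frac{\eta}{14000}\tmix(1-\eps)$. Since $\tmix\le\tmix(\eps)\lesssim_\eps\tmix$ by submultiplicativity, we also have $\tmix\asymp_\eta1$.

It only remains to check that $1/\trel\asymp_\eta\log N$. The upper bound holds because a foot has total rate $O(\log N)$. For the lower bound, we may remove the bridge. The functions that are constant on each layer form an invariant subspace, and on its orthogonal complement $L\ge K$. If $f$ is constant on each layer and has mean zero, and $f_0$ is its value on the core, then
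\begin{equation*}
\|f\|_2^2\ \le\ \|f-f_0\|_2^2\ \le\ \frac{\langle f,Lf\rangle}{\lambda_Z},
\end{equation*}
where $\lambda_Z$ is the smallest eigenvalue of $L$ on $Z$ with zero boundary condition on the core. Let $g$ equal $(0.9)^i$ on the $i$-th layer of either line, and $0$ on the core. At each layer of $Z$, the backward rate is at most half the forward rate, so $Lg\ge0.04\,r_{\min}\,g$ on $Z$, where $r_{\min}\gtrsim_\eta\log N$ is the smallest forward rate. As $g>0$ on $Z$, this gives $\lambda_Z\ge0.04\,r_{\min}$, and the proof is complete.
\end{proof}

\end{document}
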